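\documentclass[journal,letterpaper,onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\boldc}{\mathbf{c}}
\newcommand{\boldm}{\mathbf{m}}
\newcommand{\boldx}{\mathbf{x}}
\newcommand{\boldy}{\mathbf{y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bF}{\mathbb{F}}

\begin{document}
\title{Order-Optimal Torn Paper Codes for\\ Worst-Case Breaks and Edit Errors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A torn paper code must be decoded from shuffled fragments of a codeword. Polynomial-time codes achieve capacity when the breaks are random and the fragments are error-free. We consider an adversary who knows the encoding of an $n$-bit message, breaks it in $t$ places, removes or adds fragments of total length $s$, and makes $k=\epsilon n$ insertions, deletions and substitutions. Every code for this channel has redundancy $\Omega(t\log n+k\log(n/k)+s)$. For every fixed $\epsilon$ we construct deterministic polynomial-time codes that match this bound up to an absolute constant factor. In particular, $\alpha n/\log n$ breaks and $\epsilon n$ edits can be corrected together at rate $1-O(\alpha+\epsilon\log(1/\epsilon))$.

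The construction builds on the pilot recycling of Liu and Raviv, but its pilots carry no positions. Each window of the codeword is rounded to a nearby string, called its name, in such a way that $w$ edits leave only $2^{O(w)}$ possible names. The decoder recovers progressively longer hashes of the unordered set of names and uses them to recognize progressively noisier fragments. The fragments are put in order only after the last level, so the breaks are paid for once rather than at every level.
\end{abstract}

\section{Introduction}

Suppose that a message is printed on a strip of paper and handed to someone who wants to make it unreadable. That person reads the strip, alters a small fraction of its symbols, tears it wherever the damage will be greatest, and shuffles the pieces. The receiver must order the pieces and correct them, and each task obstructs the other. An error-correcting code cannot be decoded until its symbols are in place, and a fragment is hard to place while it contains errors.

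The two impairments occur together in the applications of torn paper coding. DNA strands break during storage, while synthesis and sequencing introduce insertions, deletions and substitutions at a constant rate per symbol. In the forensic identification of 3D-printed objects, the damage is deliberate~\cite{WSR,AH}.

Random breaks are now well understood. If they occur independently with probability $p_n$ and $p_n\log n\to\alpha$, the capacity is $e^{-\alpha}$, as shown by Shomorony and Vahid~\cite{SV}. Liu and Raviv~\cite{LR} achieve it in polynomial time by decoding in levels, and Xu and Wang~\cite{XW} give a related capacity-achieving scheme. The capacity with lost pieces and with random substitutions was determined in~\cite{RVS,LRnoisy}, and codes for the latter case were evaluated experimentally in~\cite{Walter}.

Less is known against an adversary. Bar-Lev et al.~\cite{BarLev} assume a lower bound on the fragment lengths. Wang, Sima and Raviv~\cite{WSR} allow $t$ arbitrary breaks, and use $O(t\log n\log\log n)$ redundant bits. Abu-Sini and Heckel~\cite{AH} add $k$ edits. Their explicit encoder has redundancy $\Theta((t+k)\log n\log\frac{n}{t+k})$, and in the presence of insertions and deletions their decoder tries all orders of the fragments. The block-edit codes of Cheng et al.~\cite{CJLWblock} are efficient, but they too spend at least $\log n$ bits on every isolated edit. These bounds give no positive rate when a constant fraction of the symbols is edited. In that regime Schulman and Zuckerman~\cite{SZ} obtain binary codes of constant rate that also withstand $\Omega(n/\log n)$ block moves, and Haeupler and Shahrasbi~\cite{HS} obtain high rates over large alphabets. With no breaks at all, the binary codes of Cheng et al.~\cite{CJLW} and Haeupler~\cite{Haeupler} have redundancy $O(k\log^2(n/k))$.

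The present work attains the optimal order of redundancy for the joint problem at every constant edit rate. For $k=\epsilon n$ edits, $t$ arbitrary breaks, and lost or foreign fragments of total length $s$, Theorem~\ref{thm:main} gives deterministic polynomial-time codes with redundancy
\[
O\bigl(t\log n+k\log(n/k)+s\bigr),
\]
where the implied constant is absolute. The decoder never errs and need not be told where one fragment ends and the next begins. Theorem~\ref{thm:lower} shows that no code does better by more than a constant factor. Thus breaks and edits together cost, up to a constant, no more than the sum of their separate costs, and this can be achieved efficiently. Even for $t=s=0$ the bound is a factor $\log(1/\epsilon)$ below that of~\cite{CJLW,Haeupler}, but our subject is the combination, for which a code against either impairment alone does not suffice. We do not determine the optimal constant, and we do not treat $k=o(n)$.

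The main ingredient is \emph{successive identification with stable names}. As in~\cite{LR}, each decoded level supplies the pilots for the next. Our pilots, however, form an unordered set, and the levels handle increasingly noisy fragments rather than increasingly short ones. A level costs only a constant number of bits per edit, because the pilots describe a rounded version of the codeword that is much less sensitive to edits than the codeword itself.

Section~\ref{sec:problem} defines the channel and reviews the methods that we use. Section~\ref{sec:names} constructs the names. Sections~\ref{sec:encoding} and~\ref{sec:decoding} give the encoder and the decoder, and Section~\ref{sec:redundancy} computes the redundancy and proves that its order is optimal.

\section{Problem Definition and Previous Results}\label{sec:problem}

\subsection{The torn paper channel with worst-case errors}

Logarithms are in base two. An \emph{edit} inserts, deletes or substitutes one bit, and $\ed(u,v)$ is the least number of edits that turns $u$ into $v$. Distance always means edit distance. A substring is a contiguous occurrence, so the words ``disjoint'' and ``overlap'' refer to positions.

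\begin{definition}
A \emph{$(t,k,s)$-attack} on a word $\boldc$ cuts it into at most $t+1$ fragments, discards fragments of total length at most $s$, and adds arbitrary \emph{foreign} strings of total length at most $s$. It then concatenates these strings and the retained fragments in any order and applies at most $k$ edits. The result is a single string $\boldy$. A \emph{$(t,k,s)$-resilient code} of redundancy $r$ encodes $n$ bits into $n+r$ bits so that the message can be recovered after every such attack.
\end{definition}

A decoder that receives a multiset of fragments can concatenate them arbitrarily, and edits made before tearing can be regarded as edits of the fragments. The definition therefore includes the channel of~\cite{AH}. It includes that of~\cite{SZ} as well, since a block move takes three cuts.

For the analysis, write $\boldy$ as a concatenation of edited \emph{copies} of the retained fragments and of foreign material of total length at most $s+k$. Fix an alignment of each retained fragment with its copy, viewed as a two-row array, so that at most $k$ columns in total are edits. For a substring $v$ of a copy, take the shortest run of columns containing $v$. The other row of this run is the \emph{source} of $v$, and its number of edit columns is the \emph{noise} of $v$. The \emph{image} and the noise of a substring of a retained fragment are defined symmetrically. Disjoint substrings occupy disjoint runs. Hence their sources are disjoint, their order within a fragment is preserved, and their noises add up to at most $k$. This gives the following counts.

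\begin{observation}\label{obs:count}
Let $m,w>0$.
\begin{enumerate}
\item[(a)] Among pairwise disjoint substrings of $\boldc$ of length at least $m$, all but $t+s/m+k/w$ lie in a retained fragment and have noise at most $w$.
\item[(b)] Among pairwise disjoint substrings of $\boldy$ of length at least $m$, all but $2t+2+(s+k)/m+k/w$ lie in one copy and have noise at most $w$.
\end{enumerate}
\end{observation}

An edit script is a word over the letters copy, delete, flip, insert $0$ and insert $1$. Counting scripts shows that for $w\ge1$,
\begin{equation}\label{eq:ball}
|\{v:\ed(u,v)\le w\}|\le\bigl(4e(|u|+w)/w\bigr)^{w}.
\end{equation}

\subsection{The pilot-recycling method of Liu and Raviv}

In~\cite{LR}, known bits of density $\rho$ locate the fragments that are longer than about $(\log n)/\rho$. These fragments allow one more level of the codeword to be decoded, which raises $\rho$. Each level has just enough parity for the fragments that are still too short, and this amount is known because the breaks are random. An adversary, however, can spend all $t$ breaks on fragments just below the threshold of any one level. If the density doubles from level to level, then every level needs order $t\log n$ parity bits, since the encoder does not know which one will be attacked.

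\subsection{Hashing and linking methods}

The codes of~\cite{CJLW,Haeupler} follow Irmak, Mihaylov and Suel~\cite{IMS} in recovering hashes of ever shorter blocks. Each of their $\log(n/k)$ levels repairs $O(k)$ hashes of $\Theta(\log(n/k))$ bits. Haeupler's randomized protocol~\cite{Haeupler} spends only $O(k)$ bits per level, but it requires errors that do not depend on its hashes. The codes of~\cite{WSR,CJLWblock,AH} instead protect the set of \emph{links} between consecutive substrings of length $\Theta(\log n)$. A break destroys few links, regardless of the fragment lengths. At a constant edit rate, however, every such substring may contain an edit, and then no link survives.

We use links too, but only after the substrings have been identified. The mask of Section~\ref{sec:encoding}, the markers, and the use of monotone matchings come from~\cite{CJLW}. The choice of primes is the syndrome compression of~\cite{SGB}, and the protection of the redundant bits follows~\cite{SZ}. Hashing at several scales has also been used to reconcile noisy point sets approximately~\cite{MM}.

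We need two standard tools. The first is a consequence of algebraic geometry codes; a derivation for all lengths is included in Appendix~\ref{app:omitted}.

\begin{lemma}\label{lem:syndrome}
For $m,b,d\ge1$, every vector in $(\{0,1\}^b)^m$ has a \emph{$d$-syndrome} of $O(d(b+\log(2+m/d)))$ bits. The vector can be recovered from its $d$-syndrome and any vector that differs from it in at most $d$ coordinates. Both computations are deterministic and take time polynomial in $m$ and $b$.
\end{lemma}

The $d$-syndrome of a subset of a finite universe is that of its indicator vector. It allows the subset to be recovered from any set at symmetric difference at most $d$.

\begin{lemma}[\cite{NN,AGHP}]\label{lem:generator}
For every $d=O(\log n)$, there is a polynomial-time generator with a seed of $O(\log n)$ bits and an output of $n$ bits, any $d$ of which are within total variation distance $n^{-4}$ of uniform.
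\end{lemma}

\section{Successive Identification with Stable Names}\label{sec:names}

We first fix the parameters. By~\eqref{eq:ball}, there is an absolute constant $\theta\le1/100$, a power of two, with the following property:
\begin{equation}\label{eq:theta}
|\{v:\ed(u,v)\le24\theta m\}|\le2^{m/8}\qquad\text{whenever }m\ge1/\theta\text{ and }|u|\le2m.
\end{equation}
Let $\beta=2/\theta$ and $\kappa=4\beta+2$. Until Theorem~\ref{thm:main}, we assume that $\epsilon=2^{-L}$ is below a sufficiently small absolute constant, that $k=\epsilon n$, that $t\log n+s=O(n)$, and that $n$ is sufficiently large in terms of $\epsilon$. All constants implied by $O(\cdot)$ are absolute.

\begin{definition}\label{def:parameters}
Let $N=\epsilon^{-2}$, $M=\epsilon^{-3}$, $\lambda=\lceil\log n\rceil$ and $\Lambda=800\lambda$. Let $\ell$ be the least multiple of $M$ with $\ell\ge20\Lambda$, and assume that $\ell$ divides $n$. A word $\boldx\in\{0,1\}^n$ is divided into $K=n/\ell$ \emph{windows} $x_1,\dots,x_K$ of length $\ell$. Each window is divided into \emph{blocks} of length $M$, and each block into \emph{cells} of length $N$. For $0\le j\le J=\log(\theta/\epsilon)$, let
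\[
w_j=2^j\epsilon\ell,\qquad E_j=t+s/\ell+k/w_j .
\]
Finally, let $B$ be the least power of four with $B\ge10L$, and let $D=t\ell+s+k$ and $k'=k+D/B$.
\end{definition}

Level $j$ will recognize the windows with at most $w_j$ edits, and $E_j$ bounds the number of other windows. Note that $\ell=\Theta(\log n)$, $w_J=\theta\ell$, $E_J\ell=O(D)$ and $B=\Theta(L)$.

The next lemma rounds a cell so that few edits leave few possible outcomes. Its proof applies the exponential-shift clustering of Miller, Peng and Xu~\cite{MPX} to the edit metric. The use of this clustering to bound the number of clusters that meet a ball is due to Filtser~\cite{Filtser}.

\begin{lemma}\label{lem:rounding}
There is a map $\pi:\{0,1\}^N\to\{0,1\}^N$ such that, for every $u\in\{0,1\}^N$ and every integer $w\ge0$,
\begin{enumerate}
\item[(A)] $\ed(u,\pi(u))\le\theta N$;
\item[(B)] $\pi$ takes at most $24N2^{\beta(2w+1)}$ values on the $N$-bit strings within distance $w$ of $u$.
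\end{enumerate}
\end{lemma}

\begin{proof}
Give each $c\in\{0,1\}^N$ an independent integer shift $\delta_c\ge0$ with $\Pr(\delta_c\ge a)=2^{-\beta a}$ for integers $a\ge0$. Let
\[
f(u)=\max_c\bigl(\delta_c-\ed(c,u)\bigr),
\]
and let $\pi(u)$ be a maximizer. Since $f(u)\ge\delta_u\ge0$, we have $\ed(u,\pi(u))\le\max_c\delta_c$. Hence (A) fails with probability at most $2^N2^{-\beta\theta N}=2^{-N}$.

For (B) it suffices to consider $w\le N$. Fix $u$ and $w$, and let $Z_a$ count the strings $c$ with $\delta_c-\ed(c,u)\ge a$. This is a sum of independent indicators, and its mean $\mu_a$ satisfies $\mu_{a-1}\le2^\beta\mu_a$. Let $a$ be the largest integer with $\mu_a\ge4N$. Then $Z_a\ge1$, and hence $f(u)\ge a$, except with probability $e^{-4N}$. Moreover, $\mu_{a-2w}\le4N2^{\beta(2w+1)}$. By the Chernoff bound, $Z_{a-2w}\le24N2^{\beta(2w+1)}$ except with probability $2^{-24N}$.

A union bound gives a choice of shifts for which (A) and both events hold for all $u$ and $w$. Now let $\ed(u,u')\le w$ and $c=\pi(u')$. The triangle inequality gives
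\[
\delta_c-\ed(c,u)\ge f(u')-w\ge f(u)-2w\ge a-2w,
\]
so $c$ is one of the strings counted by $Z_{a-2w}$.
\end{proof}

Since $N$ depends only on $\epsilon$, such a map can be found by exhaustive search in time independent of $n$.

\begin{definition}
The \emph{name} $\nu(u)$ of $u\in\{0,1\}^\ell$ is obtained by applying $\pi$ to each of its cells. In particular, $\ed(u,\nu(u))\le\theta\ell$. For any string $v$, let
\[
\cL_w(v)=\{\nu(u):u\in\{0,1\}^\ell,\ \ed(u,v)\le w\}.
\]
\end{definition}

\begin{lemma}\label{lem:list}
If $|v|\le2\ell$ and $w\ge\epsilon\ell$ is an integer, then $|\cL_w(v)|\le2^{\kappa w}$.
\end{lemma}

\begin{proof}
Let $q=\ell/N$. An alignment of $u$ with $v$ cuts $v$ into parts $v_1,\dots,v_q$, where $v_a$ is at some distance $d_a$ from the $a$th cell of $u$ and $\sum_ad_a\le w$. There are at most $\binom{3\ell}{q}\le(3eN)^q$ ways to cut $v$, and at most $2^{w+q}$ choices of $(d_a)$. The $N$-bit strings within distance $d_a$ of $v_a$ are within distance $2d_a$ of any one of them. By Lemma~\ref{lem:rounding}, $\pi$ takes at most $24N2^{\beta(4d_a+1)}$ values on them. Therefore
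\[
|\cL_w(v)|\le2^{(4\beta+1)w}\bigl(144eN^22^\beta\bigr)^q.
\]
The logarithm of the last factor is $O(L\epsilon^2\ell)$, which is at most $\epsilon\ell\le w$.
\end{proof}

We can now describe the decoder informally. At level $j$ it knows the unordered set of hashes of the names, each of length $\log K+O(w_j)$. By Lemma~\ref{lem:list}, this is enough to find the names of almost all windows with at most $w_j$ edits, wherever they lie in $\boldy$. The decoder can therefore predict the next set of hashes with $O(E_j)$ mistakes. Because the set is unordered, repairing a mistake costs $O(w_j)$ bits rather than $\log n$. Level $j$ thus costs
\[
O(E_jw_j)=O\bigl(k+(t+s/\ell)w_j\bigr)
\]
bits. The first term is paid fewer than $L$ times, and the second forms a geometric series.

\begin{remark}
Without rounding, a window with $w$ edits has about $2^{w\log(\ell/w)}$ possible values. The same recursion would then cost order $kL^2$ bits.
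\end{remark}

\section{Encoding}\label{sec:encoding}

The codeword is $\boldc=\boldx\,\|\,\text{tail}$, where $\boldx$ is a masked version of the message and the tail carries a short \emph{sketch} of $\boldx$. We first state the properties that the mask must provide.

\begin{definition}\label{def:markers}
Consider the pattern $10\cdots0$ of length $\log(8B)$. A position $a$ of a string $v$ is a \emph{marker} if the interval $[a-B,a+2B)$ lies in $v$, the pattern starts at $a$, and it starts at no other position within $B$ of $a$. If $a<a'$ are consecutive markers, then $v[a,a'+B)$ is a \emph{piece} of $v$. Its \emph{label} consists of its first $B$ bits, its last $B$ bits and its length.

A block is \emph{regular} if its substrings of length $B$ are distinct and every $B^4$ consecutive positions contain one of its markers.
\end{definition}

\begin{definition}\label{def:admissible}
For $4\le i\le K-3$, let $\Omega_i=x_{i-3}\cdots x_{i+3}$. The window $x_i$ is \emph{repetitive} if $\ell/M$ of its cells can be paired, in left-to-right order, with pairwise disjoint substrings of $\Omega_i$, each of which is disjoint from its cell and within distance $4\theta N$ of it. The word $\boldx$ is \emph{admissible} if
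\begin{enumerate}
\item[(A)] in every substring of length $\Lambda/2$, at least a $0.45$ fraction of the bits are ones;
\item[(B)] disjoint substrings with lengths in $[\ell/4,2\ell]$ are at distance greater than $6\theta\ell$;
\item[(C)] at most $\epsilon K$ windows are repetitive;
\item[(D)] at most an $\epsilon$ fraction of the blocks are not regular.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:mask}
Let $G$ be the generator of Lemma~\ref{lem:generator} with $d=7\ell$. For every message $\boldm\in\{0,1\}^n$, a seed for which $\boldx=\boldm\oplus G(\mathrm{seed})$ is admissible can be found in polynomial time.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:mask}.
\end{proof}

Fix such an $\boldx$, and write $\nu_i=\nu(x_i)$. These names are distinct by (B). Let
\[
m_j=\lceil\log K\rceil+(2\kappa+1)w_j,
\]
and note that $\ell<m_J=O(\log n)$. For a multiplier $\omega\in\bF_{2^{m_J}}$, regard $z\in\{0,1\}^\ell$ as a field element and let $h_j(z)$ be the first $m_j$ bits of $\omega z$.

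\begin{definition}
The \emph{pilot set} of level $j$ is $\cP_j=\{h_j(\nu_i):1\le i\le K\}$. A string $z\notin\{\nu_1,\dots,\nu_K\}$ is an \emph{impostor} at level $j$ if $h_j(z)\in\cP_j$ and $z\in\cL_{2w_j}(u)$ for some substring $u$ of $\boldx$ with $|u|\le2\ell$.
\end{definition}

\begin{lemma}\label{lem:hash}
For some $\omega$, every level has at most $k/\ell$ impostors.
\end{lemma}
\begin{proof}
Choose $\omega$ uniformly. If $z\ne\nu_i$, then $h_j(z)=h_j(\nu_i)$ with probability $2^{-m_j}$. By Lemma~\ref{lem:list}, the expected number of impostors at level $j$ is at most
\[
2\ell n\cdot2^{2\kappa w_j}\cdot K2^{-m_j}\le2\ell n2^{-w_j}.
\]
Since $w_0\ge\epsilon\log n$, the sum over all levels is at most $4\ell n^{1-\epsilon}\le k/\ell$.
\end{proof}

The encoder fixes such an $\omega$ by exhaustive search. Impostors are defined in terms of $\boldx$ alone, so this choice does not depend on the attack.

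The last part of the sketch corrects short segments. Let $g=\sqrt B$ and $b_j=B^4/g^j$ for $0\le j\le6$, so that $b_6=B$. Each $b_j$ divides $M$. The \emph{$b$-segments} of $\boldx$ are the parts of its division into substrings of length $b$.

For each block and each $b\in\{b_0,\dots,b_5\}$, the encoder chooses a prime with the following property. Reading strings as integers, no $b$-segment of the block is congruent modulo this prime to a different $b$-bit string within distance $2g$ of a substring of the block. By~\eqref{eq:ball}, at most $M^3\cdot O(b)^{2g}\le2^{2B}$ differences must be avoided, and each has at most $b\le2^B$ prime factors. Hence there is such a prime below $2^{4B}$. The \emph{tag} of a $b$-segment is its residue modulo this prime.

Let $C_0$ be a sufficiently large absolute constant. The sketch consists of the following items, each padded to a length that depends only on the parameters.
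\begin{enumerate}
\item \emph{Seeds.} The seed of the mask and the multiplier $\omega$.
\item \emph{Pilots.} The $K$-syndrome of $\cP_0$ and, for $0\le j<J$, the $C_0E_j$-syndrome of $\cP_{j+1}$.
\item \emph{Links.} The $C_0E_J$-syndrome of the set $\{(\nu_i,\nu_{i+1}):1\le i<K\}$.
\item \emph{Labels.} The position of the first marker in each block, and the $C_0k'$-syndrome of the set of pairs (block index, label of a piece of that block).
\item \emph{Tags.} For each $b\in\{b_0,\dots,b_5\}$, the primes and the $C_0k'$-syndrome of the vector of tags.
\item \emph{Data.} The $C_0k'$-syndrome of the vector of $B$-segments of $\boldx$.
\end{enumerate}

It remains to form the tail. Among the $2^{\Lambda/2}$ words of length $\Lambda$ with a one in every odd position, greedily choose $2^{2\lambda}$ \emph{packets} at pairwise distance greater than $24\theta\Lambda$. This is possible by~\eqref{eq:theta}. Identify the packets with pairs (index, symbol) over $\bF_{2^\lambda}$. Encode the sketch with a Reed--Solomon code over $\bF_{2^\lambda}$ that has $\lceil C_0D/\lambda\rceil$ parity symbols. By Lemma~\ref{lem:length} below, its length $n_0$ is $O(n/\lambda)\le2^\lambda$. If $\varphi_a$ is the packet for the $a$th code symbol, the tail is
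\[
0^{4\Lambda}\varphi_1\,0^{4\Lambda}\varphi_2\cdots0^{4\Lambda}\varphi_{n_0}\,0^{4\Lambda}.
\]
A substring $u$ of the tail contains at most $|u|/5+\Lambda$ ones.

\section{Levelized Decoding}\label{sec:decoding}

The decoder reads the sketch, identifies the windows level by level, puts them in order, and corrects the remaining edits. Throughout this section, fix a $(t,k,s)$-attack on $\boldc$ with output $\boldy$. The error counts below depend neither on $C_0$ nor on the length of the tail, so $C_0$ can be chosen to exceed all of their implied constants.

\subsection{Recovering the sketch}

\begin{lemma}\label{lem:tail}
The sketch can be recovered from $\boldy$ in polynomial time.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:omitted}.
\end{proof}

\subsection{Identification with recycled pilots}

The decoder obtains $\cP_0$ from its syndrome, using the empty set as its estimate. It then runs Algorithm~\ref{alg:level} for $j=0,1,\dots,J$.

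\begin{algorithm}[H]
\caption{Identification at level $j$}\label{alg:level}
\begin{algorithmic}[1]
\STATE \textbf{Input:} The string $\boldy$, the sketch and the pilot set $\cP_j$.
\STATE Call $(v,z)$ a \emph{hit} if $v$ is a substring of $\boldy$ with at least $\ell/3$ ones, $z\in\cL_{w_j}(v)$, and $h_j(z)\in\cP_j$.
\STATE Find a largest family $\cH_j$ of hits whose substrings are pairwise disjoint.
\IF{$j<J$}
\STATE Recover $\cP_{j+1}$ from its syndrome and the estimate $\{h_{j+1}(z):(v,z)\in\cH_j\}$.
\ENDIF
\end{algorithmic}
\end{algorithm}

A hit $(v,z)\in\cH_j$ is \emph{clean} if $v$ lies in one copy, has noise at most $w_j$, and has its source in $\boldx$. It is \emph{genuine} if it is clean and $z=\nu_i$ for some $i$.

\begin{lemma}\label{lem:level}
Suppose that $\cP_j$ is correct. Then all but $O(E_j)$ hits in $\cH_j$ are genuine, and all but $O(E_j)$ of the names $\nu_i$ occur in a genuine hit. The source of a genuine hit with name $\nu_i$ contains the middle bit of $x_i$. If $j<J$, then $\cP_{j+1}$ is recovered correctly.
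\end{lemma}

\begin{proof}
By Observation~\ref{obs:count}(a), at least $K-E_j$ windows have an image of noise at most $w_j$. By admissibility (A), each such image contains at least $0.43\ell-w_j\ge\ell/3$ ones, so it forms a hit with the name of its window. These images are disjoint, and hence
\begin{equation}\label{eq:manyhits}
|\cH_j|\ge K-E_j.
\end{equation}

The substring of a hit has length within $w_j\le\ell/100$ of $\ell$. By Observation~\ref{obs:count}(b), all but $O(E_j)$ hits lie in one copy and have noise at most $w_j$. The source of such a hit cannot lie in the tail, since the hit would then contain at most
\[
1.02\ell/5+\Lambda+\ell/100<\ell/3
\]
ones. At most one source meets both $\boldx$ and the tail. Thus all but $O(E_j)$ hits are clean.

Let $(v,z)$ be a clean hit with source $u$. Then $z\in\cL_{2w_j}(u)$, so $z$ is one of the names $\nu_i$ or an impostor. Moreover,
\[
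\ed(z,u)\le\theta\ell+2w_j\le3\theta\ell.
\]
Two clean hits with the same $z$ would have disjoint sources at distance at most $6\theta\ell$, contrary to admissibility (B). The clean hits therefore carry distinct strings $z$, and at most $k/\ell\le E_j$ of them carry impostors. Together with~\eqref{eq:manyhits}, this proves the first two claims. The estimate of $\cP_{j+1}$ consequently has $O(E_j)$ mistakes, which the syndrome corrects.

Finally, suppose that $z=\nu_i$, so that $\ed(u,x_i)\le4\theta\ell$. If $u$ missed the middle bit of $x_i$, one half of $x_i$ would be disjoint from $u$. This half is within distance $4\theta\ell$ of a substring of $u$, and both have length at least $\ell/4$. This again contradicts (B).
\end{proof}

\subsection{Reassembly and local alignment}

After level $J$, the decoder estimates the set of links by taking the pairs $(z,z')$ carried by hits of $\cH_J$ that are consecutive in $\boldy$.

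\begin{lemma}\label{lem:links}
The decoder recovers the ordered sequence $\nu_1,\dots,\nu_K$.
\end{lemma}

\begin{proof}
For all but $O(E_J)$ indices $i$, both $\nu_i$ and $\nu_{i+1}$ occur in genuine hits and $x_ix_{i+1}$ contains no cut. For such an $i$, the sources of the two hits contain the middle bits of $x_i$ and $x_{i+1}$. The hits therefore lie in the same copy, in the correct order. No genuine hit lies between them, because its source would contain the middle bit of a window between $x_i$ and $x_{i+1}$. Each of the $O(E_J)$ other hits separates at most one such pair.

The estimate thus contains all but $O(E_J)$ of the links. It has at most $|\cH_J|\le K+O(E_J)$ elements, so its symmetric difference with the true set is $O(E_J)$, and the syndrome corrects it. Since the names are distinct, the links determine their order.
\end{proof}

The decoder now knows the rounding $\pi(c)$ of every cell $c$, and it uses these strings to locate the blocks. Suppose that exactly one hit of $\cH_J$ carries $\nu_i$. Extend its substring by $\ell$ bits on each side, within $\boldy$, to obtain a region $R_i$. By dynamic programming, match as many cells $c$ of $x_i$ as possible, in order, to disjoint substrings of $R_i$ that are within distance $2\theta N$ of $\pi(c)$.

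Let $I$ be a block of $x_i$, and number its cells from zero. If cell $a$ is matched to a substring starting at position $z_a$, it suggests that the image of $I$ starts at $z_a-aN$. Let $\hat z$ be a median of these suggestions, and let $y_I$ be the part of $\boldy$ in the interval $[\hat z,\hat z+M)$. If there is no unique hit or no suggestion, let $y_I$ be empty. We write $x_I$ for the content of $I$.

\begin{lemma}\label{lem:align}
The blocks can be divided into \emph{good} and \emph{bad} ones so that the bad blocks have total length $O(D)$ and
\[
\sum_{I\text{ good}}\ed(x_I,y_I)\le8k.
\]
\end{lemma}

\begin{proof}
Call $x_i$ \emph{safe} if $4\le i\le K-3$ and the following conditions hold: $x_i$ is not repetitive; exactly one hit carries $\nu_i$, and that hit is genuine; and $\Omega_i$ contains no cut and has noise $k_i\le\theta\ell$. Every edit contributes to at most seven of the $k_i$. By Lemma~\ref{lem:level} and admissibility (C), only $O(E_J)$ windows are unsafe. Declare their blocks bad; these have total length $O(D)$.

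Let $x_i$ be safe. The source of its hit has length at most $1.02\ell$ and contains the middle bit of $x_i$. Hence $R_i$ contains the image of $x_i$ and is contained in the image of $\Omega_i$. Every cell $c$ of noise at most $\theta N$ has an image within distance $2\theta N$ of $\pi(c)$. A largest matching therefore omits at most $k_i/(\theta N)$ cells.

At most $k_i/(\theta N)$ matched substrings have noise greater than $\theta N$. Each of the others has a source within distance $4\theta N$ of its cell. Since $x_i$ is not repetitive, fewer than $\ell/M$ of these sources are disjoint from their cells. Call a cell \emph{well matched} if the source of its matched substring overlaps it. We have shown that all but
\[
2k_i/(\theta N)+\ell/M
\]
cells of $x_i$ are well matched. Declare a block of $x_i$ good if more than half of its cells are well matched, and bad otherwise. The bad blocks of $x_i$ have total length $O(k_i+\epsilon\ell)$, which sums to $O(k)$.

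Let $I$ be good, let $k_I$ be its noise, and let its image start at $\zeta$. If cell $a$ is well matched, some column of the alignment belongs both to this cell and to the run of its matched substring. The position of this column in $\boldy$ lies in $[\zeta+aN-k_I,\ \zeta+(a+1)N+k_I]$, and also in $[z_a,z_a+2N]$. Thus
\[
|z_a-aN-\zeta|\le2N+k_I.
\]
This holds for a majority of the suggestions, and hence for their median. The image of $I$ has length within $k_I$ of $M$, so $\ed(x_I,y_I)\le4N+4k_I$. Summing over the good blocks gives at most $4nN/M+4k=8k$.
\end{proof}

\subsection{Correcting the remaining edits}

The order of the fragments plays no further role. The decoder holds a string $y_I$ of length at most $M$ for each block, although it does not know which blocks are good. It first uses the labels to confine the errors to short segments.

\begin{lemma}\label{lem:pieces}
The decoder can compute an estimate of $\boldx$ with $O(k')$ incorrect $b_0$-segments.
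\end{lemma}

\begin{proof}
Markers are more than $B$ positions apart. Whether two positions $a<a'$ bound a piece is determined by the interval $[a-B,a'+2B)$, and any position belongs to at most four such intervals of actual pieces. One edit therefore changes the multiset of pieces in $O(1)$ elements. Consequently, the multisets of pieces of $x_I$ and $y_I$ differ in $O(\ed(x_I,y_I))$ elements. They also have at most $M/B$ elements each. By Lemma~\ref{lem:align}, the set of labels computed from the strings $y_I$ has $O(k+D/B)=O(k')$ mistakes, and the syndrome corrects them.

In a regular block, the substrings of length $B$ are distinct. The labels can thus be chained in a unique way, and the position of the first marker then gives the positions of all pieces. The decoder fills each piece, except for its last $B$ bits, from a piece of $y_I$ with the same label, if there is one. All remaining positions are set to zero.

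A piece of a regular block is filled correctly unless it is absent from $y_I$, or shares its label with a piece of $y_I$ that is not a piece of $x_I$. There are $O(\ed(x_I,y_I))$ such pieces. Each of them, and each of the two unfilled ends of the block, meets $O(1)$ segments of length $b_0=B^4$. The good regular blocks thus contribute $O(k+n/M)=O(k)$ incorrect segments. All other blocks have total length $O(D)$, by Lemma~\ref{lem:align} and admissibility (D).
\end{proof}

\begin{lemma}\label{lem:refine}
Let $0\le j\le5$. From an estimate with at most $C_0k'$ incorrect $b_j$-segments, the decoder can compute one with $O(k')$ incorrect $b_{j+1}$-segments.
\end{lemma}

\begin{proof}
Write $b=b_j$. The decoder computes the tags of its estimate and corrects them with the syndrome. In each block $I$, it then matches as many $b$-segments as possible, in order, to disjoint substrings of $y_I$. A segment may be matched to $v$ if some $b$-bit string $u'$ within distance $g$ of $v$ has the tag of that segment. The decoder writes such a $u'$ in each matched segment and zeros in the others.

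Let $d=\ed(x_I,y_I)$, and measure noise with respect to an optimal alignment of these two strings. At most $d/g$ segments have noise greater than $g$, so a largest matching omits at most $d/g$ segments. Likewise, at most $d/g$ matched substrings have noise greater than $g$. For every other match, $u'$ is within distance $2g$ of a substring of $x_I$. By the choice of the prime, $u'$ is then the correct segment.

By Lemma~\ref{lem:align}, at most $16k/g+O(D/b)$ of the $b$-segments are now incorrect. Each contains $g$ segments of length $b_{j+1}=b/g\ge B$. The number of incorrect $b_{j+1}$-segments is therefore at most $16k+O(D/B)=O(k')$.
\end{proof}

After six applications of Lemma~\ref{lem:refine}, only $O(k')$ segments of length $B$ are incorrect. The last syndrome corrects them, and removing the mask gives the message.

\section{Redundancy Calculation and Optimality}\label{sec:redundancy}

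\subsection{Redundancy and running time}

\begin{lemma}\label{lem:length}
The sketch has $O(kL+t\log n+s)$ bits.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:syndrome} to each item. The seeds take $O(\log n)$ bits. Since $2^{m_0}/K=2^{O(w_0)}$, the syndrome of $\cP_0$ takes $O(Kw_0)=O(k)$ bits. For $0\le j<J$, we have $E_j\ge k/w_j=K/2^j$, and hence
\[
\log\bigl(2+2^{m_{j+1}}/E_j\bigr)=O(j+w_j)=O(w_j).
\]
The remaining pilot syndromes therefore take
\[
O\Bigl(\sum_{j<J}E_jw_j\Bigr)
=O\Bigl(Jk+(t+s/\ell)\sum_{j<J}w_j\Bigr)
=O(kL+t\ell+s)
\]
bits. The links lie in a universe of size $2^{2\ell}$, so their syndrome takes $O(E_J\ell)=O(D)$ bits.

The marker positions and the primes take $O(B)$ bits per block, which is $O(k)$ in total. The labels lie in a universe of size $n2^{2B}$, and the tags and the $B$-segments have $O(B)$ bits each. Since $\log(n/k')\le L$, each of the last eight syndromes takes $O(k'B)=O(kL+D)$ bits.
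\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\epsilon\in(0,1/2]$, let $n$ be sufficiently large in terms of $\epsilon$, and let $k=\lfloor\epsilon n\rfloor$. For all integers $t,s\ge0$ with $t\log n+s\le n$, there is a binary $(t,k,s)$-resilient code for $n$-bit messages with redundancy at most
\[
C\bigl(t\log n+k\log(n/k)+s\bigr).
\]
The code can be constructed, encoded and decoded deterministically in time $n^{O(1)}$, with an exponent independent of $\epsilon$, $t$ and $s$.
\end{theorem}

\begin{proof}
First suppose that $\epsilon$ is below the absolute constant required in Section~\ref{sec:names}. Round it up to a power of two, and pad the message with $O(\log n)$ bits to obtain divisibility. Lemmas~\ref{lem:tail}--\ref{lem:refine} show that decoding succeeds after every attack. The tail spends $O(\lambda)$ bits on each Reed--Solomon symbol, so its length is at most a constant times the length of the sketch, plus $O(D)$. Lemma~\ref{lem:length} gives the claimed redundancy.

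For larger $\epsilon$, we have $k\log(n/k)=\Omega(n)$. Take $\boldx$ to be empty and let the sketch be the message itself. Lemma~\ref{lem:tail} still applies, and the codeword has length $O(n)$.

It remains to check the running time. The map $\pi$, the primes and the candidates $u'$ in Lemma~\ref{lem:refine} are found by searches whose size depends only on $\epsilon$. Seeds, multipliers, packets and the lists $\cL_w(v)$ are found by enumerating strings of length $O(\log n)$. Every syndrome is taken of a vector of polynomial length. Largest disjoint families are found by greedy interval scheduling, and largest ordered matchings by dynamic programming.
\end{proof}

We have made no attempt to optimize $C$ or the exponent, and both are large.

\subsection{Optimality}

The matching lower bound combines three standard counting arguments; see also~\cite{SV,WSR,AH}.

\begin{theorem}\label{thm:lower}
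Under the assumptions of Theorem~\ref{thm:main}, with $t\ge1$, every $(t,k,s)$-resilient code has redundancy
\[
r\ge\tfrac15\bigl(t\log n+k\log(n/k)+s\bigr).
\]
\end{theorem}

\begin{proof}
Let $n'=n+r$. Hamming balls of radius $k$ around codewords are disjoint, so $r\ge\log\binom{n'}{k}\ge k\log(n/k)$. The adversary can cut off and discard the last $s$ bits, so $r\ge s$. It remains to show that $r\ge\frac13t\log n$. If $t<\sqrt n$, this follows from $t\log n\le k\le r$.

Otherwise, let the adversary cut $t$ fragments of length $m=\lfloor n'/t\rfloor$ from the front of the codeword and sort them. Distinct codewords must give distinct outputs, so
\[
2^n\le\binom{2^m+t-1}{t}2^{n'-tm}.
\]
If $2^m\le t$, the right side is at most $2^{3t}<2^n$, a contradiction. Hence $2^m>t$, and the right side is at most $2^{n'}(2e/t)^t$. This gives $r\ge t\log(t/(2e))\ge\frac13t\log n$.
\end{proof}

Finally, we return to the channel of~\cite{SV,LR}.

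\begin{corollary}
Fix $\alpha\in[0,1]$ and $\epsilon\in(0,1/2]$, and let $\gamma=\alpha+\epsilon\log(1/\epsilon)$. Consider the torn paper channel with parameter $\alpha$, followed by an adversary who sees the codeword and the breaks and makes at most $\epsilon$ edits per transmitted bit. Polynomial-time codes achieve rate $1-O(\gamma)$ with vanishing error probability, and every achievable rate is at most $1-\Omega(\gamma)$.
\end{corollary}

\begin{proof}
For achievability we may assume that $\gamma$ is below a small absolute constant. Apply Theorem~\ref{thm:main} with $2\epsilon$ in place of $\epsilon$, with $s=0$, and with $t=\lceil4\gamma n/\log n\rceil$. The block length is $(1+O(\gamma))n\le2n$. By Chebyshev's inequality, there are at most $t$ breaks with probability tending to one, and on this event decoding succeeds.

Conversely, the rate is at most $e^{-\alpha}\le1-\alpha/2$ by~\cite{SV}. With probability tending to one, the adversary can also simulate a binary symmetric channel with crossover probability $\epsilon/2$. The rate is therefore at most $1-\frac\epsilon2\log(1/\epsilon)$ as well.
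\end{proof}

\appendices
\section{Omitted Proofs}\label{app:omitted}

\begin{proof}[Proof of Lemma~\ref{lem:syndrome}]
We may assume that $d$ is an integer. If $d\ge m$, send the vector itself. Otherwise, let $\varrho$ be the least power of two with $\varrho\ge16m/d$, and let $q=\varrho^2$. It suffices to find an efficiently decodable linear code over $\bF_q$ of length at least $m$ that corrects $d$ errors and has $O(d)$ parity checks. Indeed, we can split each symbol into $\lceil b/\log q\rceil$ field elements and send the syndromes of the resulting words, padded with zeros. If $d\le\varrho$, then $m\le q$, and a Reed--Solomon code suffices.

Otherwise, choose $h\ge2$ with $\varrho^{h-1}<d\le\varrho^h$. We use the following properties of the Garcia--Stichtenoth tower over $\bF_q$~\cite{GS}. Its $h$th field $F_h$ has genus at most $\varrho^h$, a totally ramified place at infinity, and $(\varrho-1)\varrho^h$ rational places lying over completely split places. The extension $F_h/F_{h-1}$ is Galois, with an elementary abelian group of order $\varrho$. Generator matrices for the one-point codes of $F_h$ can be computed in polynomial time~\cite{Shum}.

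Choose a subgroup $U$ of this Galois group with $d\le\varrho^h/|U|<2d$. Its fixed field has at least $(\varrho-1)d\ge m$ rational places below the split places. By the Hurwitz formula, its genus $\mathfrak g$ is at most $2d+1$. Its one-point codes of degree less than their length are the $U$-invariant subcodes of one-point codes of $F_h$, so they can be computed by linear algebra. The dual of the code of degree $u=8d+3$ has $O(d)$ parity checks. The basic decoding algorithm~\cite{HLP} corrects $\lfloor(u-3\mathfrak g+1)/2\rfloor\ge d$ errors in it in polynomial time.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
The \emph{frame} of a packet $\varphi$ is $0^\Lambda\varphi0^\Lambda$. We claim that if a substring $u$ of $\boldc$ is within distance $2\theta\Lambda$ of this frame, then $\varphi=\varphi_a$ for some $a$, and $u$ contains the middle bit of $\varphi_a$ in the tail.

Write $u=u_1u_2u_3$ according to the three parts of the frame. Both $u_1$ and $u_3$ have length at least $\Lambda/2$ and contain at most $2\theta\Lambda$ ones. By admissibility (A), $u_1$ does not lie inside $\boldx$, so $u_2$ lies in the tail. It contains a one and hence meets some $\varphi_a$. Since $|u|<4\Lambda$, the string $u$ lies within $0^{4\Lambda}\varphi_a0^{4\Lambda}$.

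Every odd position of a packet holds a one, so $u_1$ and $u_3$ each contain at most $5\theta\Lambda$ bits of $\varphi_a$. Thus $u_2$ contains all but $10\theta\Lambda$ bits of $\varphi_a$, including its middle bit. Since $|u_2|\le(1+2\theta)\Lambda$, it contains at most $12\theta\Lambda$ other bits. It follows that
\[
\ed(\varphi,\varphi_a)\le2\theta\Lambda+22\theta\Lambda,
\]
and hence $\varphi=\varphi_a$. This proves the claim.

The decoder finds a largest family of disjoint substrings of $\boldy$, each within distance $\theta\Lambda$ of a frame. Each member votes for the corresponding pair (index, symbol). The frames in the tail are disjoint, so by Observation~\ref{obs:count}(a) the family has at least $n_0-O(D/\lambda)$ members. By Observation~\ref{obs:count}(b), all but $O(D/\lambda)$ members lie in one copy and have noise at most $\theta\Lambda$. By the claim, these members vote correctly and for distinct indices. Hence all but $O(D/\lambda)$ indices receive exactly one vote, which is correct, and Reed--Solomon decoding recovers the sketch.
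\end{proof}

\section{Supporting Estimates for the Mask}\label{app:mask}

\begin{proof}[Proof of Lemma~\ref{lem:mask}]
Each event considered below depends on at most $7\ell$ bits of $\boldx$. We compute its probability for uniform bits; under the generator, it increases by at most $n^{-4}$.

\emph{Property (A).} By Hoeffding's inequality, a fixed substring of length $\Lambda/2=400\lambda$ violates (A) with probability at most $e^{-2\lambda}$. There are at most $n$ such substrings, so (A) fails with probability $o(1)$.

\emph{Property (B).} Fix two disjoint substrings and condition on the first. By~\eqref{eq:theta}, the second is within distance $6\theta\ell$ of it with probability at most $2^{\ell/8-\ell/4}\le n^{-4}$. There are at most $4\ell^2n^2$ pairs, so (B) also fails with probability $o(1)$.

\emph{Property (C).} If $x_i$ is repetitive, then $q=\lceil\ell/(2M)\rceil$ of the substrings in Definition~\ref{def:admissible} lie on the same side of their cells. Given the side, the number of choices of these cells and substrings is at most
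\[
\binom{\ell/N}{q}\binom{7\ell}{q}(2N)^q\le M^{3q}.
\]
Expose the bits of $\Omega_i$ starting from that side. When a chosen cell is reached, its partner is already known and the cell is still uniform. By~\eqref{eq:theta}, the two are within distance $4\theta N$ with probability at most $2^{-7N/8}$. Hence $x_i$ is repetitive with probability at most $2(M^32^{-7N/8})^q\le\epsilon/20$.

\emph{Property (D).} Two substrings of length $B$ at different positions are equal with probability $2^{-B}$, even if they overlap. The marker pattern cannot overlap itself, so a position far enough from the ends of a block is a marker with probability at least
\[
\frac1{8B}\Bigl(1-\frac{2B}{8B}\Bigr)=\frac3{32B}.
\]
This event depends on an interval of $3B$ bits, and any $B^4$ consecutive positions contain $\lfloor B^3/3\rfloor$ disjoint such intervals. A block therefore fails to be regular with probability at most
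\[
M^22^{-B}+Me^{-B^2/40}\le\epsilon/20.
\]

By Markov's inequality, (C) and (D) each fail with probability at most $1/10$. Some seed thus gives an admissible word. There are polynomially many seeds. Properties (A), (B) and (D) can be checked directly, and (C) by dynamic programming.
\end{proof}

\end{document}
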